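# Convergence Laws for Monadic Second-Order Logic with Averaging

Claude

*Autonomous unpublished manuscript*

**Abstract.** The known convergence laws for logics with averaging quantify over nodes. We add monadic second-order quantifiers: suprema and infima over all assignments of a feature to the nodes, alternating to any depth. We prove that every closed term built from these quantifiers, global and local averages, and Lipschitz connectives converges in probability to a constant on the random featured graph $G(n,c/n)$ and on random regular graphs. So every game with boundedly many rounds, in which two players colour the nodes and are paid according to local statistics, has a limiting value. The proof follows the pattern of the Shelah–Spencer theorem, with entropy in the role of dimension. Its main step shows that, outside a set of superexponentially small probability, a coloured graph either is detected by the likelihood ratio of a planted model or gives every term its typical value.

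## 1 Introduction

First-order sentences have limiting probabilities on $G(n,c/n)$ [Lyn92]. Adam-Day, Benedikt and Larrauri [ABL25] extended this to a real-valued logic with averages, suprema over nodes, and Lipschitz connectives. Both results rest on locality. They therefore say nothing about quantities such as the largest cut or the smallest bisection, which require a quantifier over sets of nodes.

Set quantifiers can destroy convergence, because they can encode arithmetic on a small part of the graph [KS85]. Averages cannot see a small part of the graph. We show that on sparse random graphs, once nodes are accessed only through averages, convergence holds for **every** monadic second-order term (Theorem 1).

A single set quantifier already expresses minimum bisection and the local-global convergence problem of [BR11, HLS14]. Our main concern is alternation, which raises a further difficulty. In a term $\sup_Z\inf_{Z'}\tau$, the first player sees the graph and then chooses among exponentially many colourings. She can therefore realize events of probability $e^{-\Theta(n)}$, and concentration inequalities do not control the resulting coloured graph.

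We show that every deviation of this cost has an explicit cause, namely a hidden colouring that a random graph would not have. Adding such colourings until none is left produces a *closed* graph, and closed graphs are typical up to probability $e^{-\omega(n)}$ (Theorem 4). This is strong enough to sustain an induction on quantifiers.

**Organization.** Section 2 discusses related work and Section 3 defines the logic. Section 4 states and proves the convergence law, and Section 5 discusses its limits. Three probabilistic arguments are deferred to the appendices.

## 2 Related work

The closest logical result is [ABL25]. Benedikt and Zhukovskii [BZ26] treat irrational exponents and summation, and Koponen [Kop25] treats continuous structures. None of these logics has set quantifiers. Boolean monadic second-order logic on $G(n,c/n)$ is studied in [SS94].

For one set quantifier, limits are known when the interaction has a convexity property [BGT13]. In a class of that kind, the Mézard–Parisi formula was recently proved [OAI26]. Non-convex mean-field models are treated in [CHI26]. The sparse non-convex case, including minimum bisection, is listed as open in [Gam26]. Necessary and sufficient entropy conditions, with a gap between them, for a colouring to exist on random regular graphs appear in [BS18, BBS22]. We know of no general convergence theorem for alternating quantifiers on sparse graphs.

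We borrow several ideas.

- Closures and extension axioms come from [SS88, BS97].
- Our dimension function is the entropy of Bowen [Bow10] and of Bordenave and Caputo [BC15].
- Comparing a random graph with a planted one goes back to [AC08].
- Appendix A uses the cavity scheme of [ASS03] and pinning [Mon08], as combined in [CKPZ18]. It makes rigorous use of the count of belief-propagation fixed points predicted in [MM06].
- Many mutually orthogonal replicas were used to obtain uniform estimates by Subag [Sub24].
- Lemma 9 is in the spirit of the reduction of low-degree functions to local ones in [MW22].

## 3 Preliminaries

**Conventions.** We write $H$, $I$ and $D$ for entropy, mutual information and relative entropy, and $\|\cdot\|$ for total variation distance between laws. Put $h(w)=w\log(e/w)$ for $w\le1$ and $h(w)=w$ otherwise. "W.h.p." means with probability tending to one. We often use the variational inequality
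$$D(P\|Q)\ge \mathbb E_P\varphi-\log\mathbb E_Qe^{\varphi}. \tag{V}$$

**Random featured graphs.** As in [ABL25], $\mathcal G_{\mathcal D}(n,c/n)$ is $G(n,c/n)$ with independent node features drawn from a distribution $\mathcal D$ of bounded support.

**A second-order logic with averaging.** The language $\mathrm{Agg}[\mathrm{Mean},\mathrm{LMean},\mathrm{SUP}]$ has node variables $u,v,\dots$ and feature variables $Z,Z',\dots$. The atomic terms are constants, $\mathrm{val}_i(u)$, $E(u,v)$, $u=v$ and $Z(u)$. Terms are closed under Lipschitz functions and under three operators:

- $\mathrm{Mean}_v\,\tau$, the average over all nodes $v$;
- $\mathrm{LMean}_{vEu}\,\tau$, the average over the neighbours $v$ of $u$, which is $0$ if there are none;
- $\sup_Z\tau$, the supremum over all functions $Z\colon V\to[0,1]$.

Infima are obtained by negation. The operators may be nested in any order.

**Examples.** Constraints can be imposed by Lipschitz penalties. Up to an arbitrarily small error from nodes of large degree, one quantifier expresses the minimum bisection divided by $n$. Two quantifiers express the least independence ratio obtainable by deleting $\alpha n$ nodes. With $k$ quantifiers one obtains the value of a $k$-round colouring game.

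## 4 Convergence in Probability for Linear Sparse Erdős–Rényi

**Theorem 1.** *Let $\tau$ be a closed term of $\mathrm{Agg}[\mathrm{Mean},\mathrm{LMean},\mathrm{SUP}]$. For every $c>0$, the value of $\tau$ on $\mathcal G_{\mathcal D}(n,c/n)$ converges in probability to a constant. The same holds on uniformly random $d$-regular graphs, for every fixed $d$.*

The proof is organized as follows.

- Subsections 4.1 and 4.2 define planted models and closed graphs.
- Subsection 4.3 shows that if a closed graph has a closed colouring, then the planted model of that colouring is close to the random graph *at every size*.
- Subsection 4.4 proves the converse, an extension axiom: closed graphs realize every such planted model, and do so by a closed colouring.
- Subsection 4.5 carries out the induction on quantifiers, and Subsection 4.6 deduces Theorem 1.

### 4.1 Auxiliary Definitions

**Coloured graphs.** Fix a degree bound $\Delta$. Unless stated otherwise, $C$ and $c_0$ denote positive constants depending only on $\Delta$.

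In a *graph* on $[n]$, each vertex has an ordered list of at most $\Delta$ *darts*, each directed out or in. The $m$ edges form a bijection from out-darts to in-darts. Vertices and edges carry colours from finite sets, and a dart has the colour of its edge. The edges of one colour form a *class*. The *star* of a vertex records its colour and the directions and colours of its darts. The *profile* of the graph is the empirical distribution of its stars.

The *planted model* $Q_\mu$ is the uniform law on graphs with profile $\mu$, and $\mathbb E_\mu$ is its expectation. Given the stars, it is an independent uniform bijection in each class.

The *distance* between two graphs is the number of vertices whose stars or dart partners differ. A *switch* exchanges two darts of the same direction and colour. A function is *$\Lambda$-Lipschitz* if it is isomorphism-invariant and a switch changes it by at most $\Lambda$. A *$\Lambda$-Lipschitz tilt* of $Q_\mu$ is a law proportional to $e^\Phi Q_\mu$ with $\Phi$ such a function. To *delete* an edge is to remove its darts and record their data in the vertex colours.

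**Sequences.** All objects are sequences in $n$, with colour sets independent of $n$. We pass to subsequences freely, so profiles may be assumed to converge. There are only polynomially many profiles. Hence selecting or averaging over them costs a factor $e^{o(n)}$. To prove that something holds w.h.p., we may condition on a profile of probability $n^{-O(1)}$.

The following facts are standard. Part (a) is Azuma's inequality for random bijections and its dual form [Mau79, Mar96]. Part (b) is the obvious coupling, and (c) is a first-moment bound.

**Fact 2.**

(a) *If $\Phi$ is $\Lambda$-Lipschitz, then $Q_\mu(|\Phi-\mathbb E_\mu\Phi|\ge un)\le2e^{-u^2n/(C\Lambda^2)}$. An invariant law $P$ can be coupled with $Q_\mu$ at expected distance at most $C\sqrt{nD(P\|Q_\mu)}$.*

(b) *$Q_\mu$ and $Q_{\mu'}$ can be coupled at distance at most $Cn\|\mu-\mu'\|$.*

(c) *For fixed $r$ and $u>0$, the $Q_\mu$-probability that $un$ vertices lie on cycles of length at most $r$ is $e^{-\omega(n)}$.*

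When two coupled graphs with invariant laws have the same profile, we relabel vertices so that they have the same stars. This changes their distance by at most a constant factor.

A limit profile can be approximated at **every** size $N$. Indeed, the balance equations between out-darts and in-darts are rational, so we can round within the support and add $O(1)$ isolated vertices. For limit profiles define
$$W(\mu,\nu)=\limsup_{N\to\infty}\frac1N\min_{\text{couplings of }Q_\mu,\,Q_\nu}\mathbb E[\text{distance}].$$
Here $N$ runs over all integers, and only the colours common to both profiles are compared.

**Refinements.** A graph $Y$ is a *$q$-refinement* of $X$ if it adds a further colour from $[q]$ to every vertex and edge. We use the same word for profiles. Let $N_\nu(X)$ count the refinements of $X$ with profile $\nu$. By Stirling's formula, $\mathbb E_\mu N_\nu=e^{nf(\nu|\mu)+o(n)}$, where
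$$f(\nu|\mu)=H(\nu\text{-star}\mid\mu\text{-star})-\frac mn\,H(\nu\text{-edge colour}\mid\mu\text{-edge colour}).$$
The function $f$ is additive along chains of refinements. On $q$-refinements it is bounded and uniformly continuous, with bounds depending only on $q$. The *likelihood ratio* $L_\nu=N_\nu/\mathbb E_\mu N_\nu$ is the density of the underlying graph of $Q_\nu$ with respect to $Q_\mu$.

Put $X^{(0)}=X$. Let $X^{(r+1)}$ add to each edge the two stars of $X^{(r)}$ at its ends, together with the positions of its darts. If $Y$ is a $q$-refinement of $X$, then $Y^{(r)}$ is a $q_r$-refinement of $X^{(r)}$, with $q_r$ depending only on $q$ and $r$.

If $\mu_r$ is the profile of some $X^{(r)}$, then $N_{\mu_r}\le1$. So $Q_{\mu_r}$ is $Q_\mu$ conditioned on an event, and Fact 2(a) gives
$$f(\mu_r|\mu)\le0,\qquad W(\mu_r,\mu)\le C\sqrt{-f(\mu_r|\mu)}. \tag{1}$$

### 4.2 Tests and Closed Graphs

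A *test* over $\mu$ is a function
$$T(X)=\sum_Ya(\text{profile of }Y),\qquad a\ge0,\quad \mathbb E_\mu T\le1,$$
where $Y$ ranges over the $q$-refinements of $X$ for some fixed $q$. Equivalently, it is a combination of likelihood ratios with nonnegative weights of total at most one.

Let $A$ be an invariant set of graphs with profile $\mu$.

- $A$ is *large* if $Q_\mu(A)\ge e^{-O(n)}$.
- $A$ is *$\epsilon$-closed* if every test is at most $e^{\epsilon n+o(n)}$ on $A$.
- A law $P$ is *$\epsilon$-generic* if $\mathbb E_PT\le e^{\epsilon n+o(n)}$ for every test $T$.

By Markov's inequality and diagonalization over $q$, an $\epsilon$-generic law lies w.h.p. in an $\epsilon$-closed set. The law $Q_\mu$ itself is $0$-generic.

**Lemma 3.**

(a) *If $\nu$ refines $\mu$ and $T$ is a test over $\nu$, then $T^\downarrow(X)=\sum_YT(Y)/\mathbb E_\mu N_\nu$ is a test over $\mu$. Here $Y$ ranges over the refinements of $X$ with profile $\nu$.*

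(b) *For a test $T$ and a set $S$ of edges, let $T_S(X)$ be the mean of $T$ after the darts of $S$ are rematched uniformly within classes. The average $\widetilde T$ of $T_S$ over all $|S|\le wn$ is a test, and $T_S\le e^{Ch(w)n}\widetilde T$.*

(c) *Deleting at most $wn$ edges from members of an $\epsilon$-closed set, with a common resulting profile, gives an $(\epsilon+Ch(w))$-closed set.*

(d) (Closure.) *Let $\Phi\le0$ be invariant, possibly taking the value $-\infty$, with $\mathbb E_\mu e^\Phi\ge e^{-C_0n}$. For every $\epsilon>0$ there is a refinement $\nu$ such that $\mathbb E_\nu e^\Phi\ge e^{-C_0n-o(n)}$ and the law proportional to $e^\Phi Q_\nu$ is $\epsilon$-generic.*

*Proof.* Part (a) is immediate.

For (b), rematching preserves $Q_\mu$. Also, $T_S$ is a sum over refinements that mark $S$ and store the extra colours of its darts at the vertices, with weights depending only on the profile.

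For (c), a test on the smaller graph is a test on the original graph with the deleted edges marked. Marking has $f\le Ch(w)$, so (a) applies.

For (d), choose $\nu$ so that the exponential rate of $\mathbb E_\nu e^\Phi$ is at least that of $\mu$ and within $\epsilon$ of the supremum over all refinements. The tilted mean of a further likelihood ratio $L_{\nu'}$ is $\mathbb E_{\nu'}e^\Phi/\mathbb E_\nu e^\Phi$. ∎

Let $\mathcal F$ be the smallest class of functions on coloured graphs that contains the densities of rooted balls and is closed under Lipschitz connectives and under
$$F\mapsto\max\{F(Y): Y\text{ adds vertex colours from }[q]\text{ to }X\}.$$
Each $F\in\mathcal F$ is bounded, and changes by at most $C_F/n$ per unit of distance.

**Theorem 4 (Closed graphs are typical).** *Let $F\in\mathcal F$.*

(i) *For every limit profile $\mu$, the limit $F(\mu)=\lim_{N\to\infty}\mathbb E_\mu F$ exists.*

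(ii) *For every $\delta>0$ there is $\epsilon>0$ such that, for every $\mu$ and every $\epsilon$-closed $A$,*
$$Q_\mu\big(X\in A,\ |F(X)-F(\mu)|>\delta\big)=e^{-\omega(n)}.$$

In both parts $\mu$ may have any finite number of colours that $F$ ignores.

### 4.3 Combinatorial Part: Closed Colourings Determine Planted Models

The first proposition is the only place where different sizes are compared. If a planted model is far from the random graph at *some* large sizes, then *every* graph with its local statistics is detected by a test. It is proved in Appendix A.

**Proposition 5 (Detection).** *For all $q$ and $y>0$ there are $\rho$ and $\delta>0$ with the following property. Let the limit profile $\nu$ be a $q$-refinement of $\mu$. Let $Y$ refine $X$, have $o(n)$ cycles of each fixed length, and have its distribution of $\rho$-balls within $\delta$ of the local limit of $Q_\nu$. Then some test, using a number of colours bounded in terms of $q$ and $y$, satisfies*
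$$\log T(X)\ge\big(c_0W(\nu,\mu)^2-y\big)n-o(n).$$

An arbitrary colouring need not have the local statistics of a planted model. Appendix B corrects this by a small rewiring and obtains the following.

**Proposition 6.** *For all $\Lambda,q$ and $y>0$ there is $R_0$ with the following property. Let $\nu$ be a $q$-refinement of $\mu$, and let $\hat P$ be a $\Lambda$-Lipschitz tilt of $Q_\nu$. Let $\mathcal G$ be an event of $\hat P$-probability $n^{-O(1)}$ on which $Y^{(R_0)}$ has constant profile. Write $\nu_r,\mu_r$ for the profiles of $Y^{(r)},X^{(r)}$ on $\mathcal G$.*

*Then there are $R\le R_0$ and a test $T$ over $\mu$ such that, with $\hat P$-probability at least $e^{-yn}$, the graph $Y$ differs from a member of $\mathcal G$ in at most $yn$ edges and*
$$\log T(X)\ge\big(c_0W(\nu_R,\mu_R)^2-y\big)n.$$

**Lemma 7.** *Let $\nu$ refine $\mu$, and let $A'$ be a large $\epsilon$-closed set over $\nu$. Suppose that the underlying graph of each member differs in at most $wn$ edges from a member of an $\epsilon$-closed set over $\mu$. Then $W(\nu,\mu)\le C\sqrt{\epsilon+h(w)}$.*

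*Proof.* Delete the differing edges, and keep a large subset with a common profile. By Lemma 3(c) and Fact 2(b), this reduces the claim to the case $w=0$. Say that $\nu$ is a $q$-refinement.

Let $\mathrm{dist}(Y)$ be the least number of edges in which $Y$ differs from a member of $A'$ with the same stars. Let $\hat P\propto e^{-\Lambda\,\mathrm{dist}}Q_\nu$, and put $u=\mathbb E_{\hat P}\,\mathrm{dist}/n$. As a function of $\Lambda$, the quantity $u$ is nonincreasing, and its integral is at most $-\frac1n\log Q_\nu(A')=O(1)$. We can therefore fix a large $\Lambda$ with $\Lambda u$ as small as we like.

Take $y\ll1/\Lambda$, and put $u'=2u+y$ and $\mathcal N=\{\mathrm{dist}\le u'n\}$. We claim that every test $T$ over $\mu$ or over $\nu$ satisfies
$$\mathbb E_{\hat P}[T;\mathcal N]\le e^{\epsilon'n+o(n)},\qquad\epsilon'=\epsilon+Ch(u')+C(\Lambda+\log q)u'. \tag{2}$$
There are $e^{Ch(u')n}$ choices for the set of darts on which $Y$ differs from a member of $A'$. Fix one, and condition on everything outside it. The matching on these darts has density at most $e^{C(\Lambda+\log q)u'n}$ with respect to a uniform rematching within classes. Lemma 3(b) and closedness now give (2).

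Apply Proposition 6 with $\mathcal G\subseteq\{\mathrm{dist}\le2un\}$. By (2), $c_0W(\nu_R,\mu_R)^2\le\epsilon'+2y$. Applying (2) to $L_{\nu_R}$ and $L_{\mu_R}$ shows that $-f(\nu_R|\nu)$ and $-f(\mu_R|\mu)$ are at most $\epsilon'$. Now use (1) and the triangle inequality, and let $\epsilon'\to\epsilon$ and $y\to0$. ∎

A *$(q,M)$-free energy* is a function
$$\Xi(X)=\log\sum_Y e^{n\,g(\text{profile of }Y)},$$
where $Y$ ranges over the $q$-refinements of $X$, and $g$ is bounded by $M$ and $M$-Lipschitz in total variation. It changes by at most $C_\Xi$ per unit of distance, where $C_\Xi$ depends only on $q$ and $M$. A *Gibbs sample* is a refinement drawn with probability proportional to its summand.

**Lemma 8 (Upper bound).** *For all $\Lambda,q,M$ and $y>0$ there is $R$ with the following property. Let $P$ be an $\epsilon$-generic $\Lambda$-Lipschitz tilt of $Q_\mu$, with $\epsilon\le1$. Let $Y$ be a Gibbs sample on $X\sim P$. Then w.h.p. the profile $\nu$ of $Y^{(R)}$ satisfies*
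$$f(\nu|\mu)+g(\nu)\le\tfrac1n\mathbb E_\mu\Xi+C\,C_\Xi\sqrt\epsilon+y. \tag{3}$$
*Consequently $\mathbb E_P\Xi\le\mathbb E_\mu\Xi+C(C_\Xi+1)\sqrt\epsilon\,n+o(n)$.*

*Proof.* Given its profile, $Y$ has a $(\Lambda+CC_\Xi)$-Lipschitz tilted law, under which the density of $X$ with respect to $P$ is $n^{O(1)}$. Apply Proposition 6 with error $y'\ll y$. Genericity gives $c_0W(\nu_R,\mu_R)^2\le\epsilon+2y'$ and $-f(\mu_R|\mu)\le\epsilon$. Hence $W(\nu_R,\mu)\le C\sqrt{\epsilon+y'}$.

We have $\mathbb E_{\nu_R}\log L_{\nu_R}\ge0$ and $\Xi\ge\log N_{\nu_R}+ng(\nu_R)$. So $f+g\le\frac1n\mathbb E_{\nu_R}\Xi+o(1)$ at radius $R$, which gives (3) there. By (1), inequality (3) persists at radius $R_0$.

Finally, w.h.p. $\Xi\le\log N_\nu+ng(\nu)+o(n)$ and $\log N_\nu\le nf(\nu|\mu)+\epsilon n+o(n)$. Let $y\to0$. ∎

### 4.4 Combinatorial Part: The Extension Axiom

We need two tools. The first says that, after a little noise, independent samples of any colouring are correlated only through local information. It is proved in Appendix C.

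**Lemma 9 (Orthogonal copies).** *For all $q$ and $\gamma>0$ there is $\rho$ with the following property. Fix any invariant rule for sampling a $q$-refinement, and let $X\sim Q_\mu$. For a suitable $s\ge(1-\gamma)m$, keep $s$ uniformly random edges of $X$ and complete them uniformly to a graph $X'$. Sample a refinement of $X'$, and copy its extra colours to the vertices and kept edges of $X$. Give the other edges colour $1$.*

*Run this procedure twice, independently given $X$. With probability at least $1-\gamma$, the empirical joint law of the two edge colours is within $\gamma$ of being conditionally independent given the edge colour in $X^{(\rho)}$.*

The second tool hides a small tilted matching inside a uniform one.

**Lemma 10 (Domination).** *Suppose that class $c$ has $n_c$ free darts of each direction. Let $\phi$ be a function of partial matchings $S$ with $b_c\le e^{-3\Lambda-6}n_c$ edges in class $c$, and suppose that a switch changes $\phi$ by at most $\Lambda$. Then there is a joint law $\Pi$ of $S$ and a perfect matching $S\cup U$ such that:*

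- *$S\cup U$ is uniform;*
- *$S$ has law proportional to $e^\phi$;*
- *given $S$, a switch changes the log-density of $U$ by at most $1$.*

*Proof.* Let $\phi'$ be a function that a switch changes by at most $\Lambda+1$. For a perfect matching $G$ put $z(G)=\sum_{S\subseteq G}e^{\phi'(S)}$. Draw $G$ uniformly, and then $S\subseteq G$ with probability $e^{\phi'(S)}/z(G)$.

Exchanging an edge of $S$ for another edge of $G$ in the same class takes two switches. So a given edge lies in $S$ with probability at most $2e^{2\Lambda+2}e^{-3\Lambda-6}$. A switch of $G$ affects only the terms of $z(G)$ containing one of two edges, so it changes $\log z$ by at most $1$. By equivariance, the same bound holds for $\log\mathbb E[1/z(G)\mid G\supseteq S]$, where the expectation is uniform.

Hence $\phi'\mapsto\phi-\log\mathbb E[1/z(G)\mid G\supseteq S]$ maps a compact convex set of functions, modulo constants, continuously to itself. A Brouwer fixed point gives $\Pi$. ∎

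**Proposition 11 (Lower bound).** *For all $\Lambda,q,M$ and $\delta>0$ there is $\epsilon>0$ with the following property. Let $P$ be an $\epsilon$-generic $\Lambda$-Lipschitz tilt of any $Q_\mu$, and let $\Xi$ be a $(q,M)$-free energy. Then some law $P^*$ satisfies*
$$D(P^*\|P)\le\delta n,\qquad\mathbb E_{P^*}\Xi\ge\mathbb E_\mu\Xi-\delta n.$$

*Proof.* We let the tilt control a growing fraction of the edges.

A *time-$t$ prefix* $X_t$ consists of the stars of $X$ and a uniformly random set of $tm_c+o(n)$ edges from each class $c$, the numbers being prescribed. A *time-$t$ tilt* has density proportional to $e^{\phi(X_t)}$, with $\phi$ $\Lambda$-Lipschitz, relative to the uniform law of $(X_t,X)$. Tests may see which edges lie in the prefix.

Given a tilt $P$ at a later time, let $P_t$ be obtained by choosing a uniform time-$t$ sub-prefix and completing it uniformly. This is a time-$t$ tilt with the same $\Lambda$, since switches commute with conditional expectation. It is $\epsilon$-generic if $P$ is, since averaging a test over these choices gives a test.

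Fix $\Lambda$ and $\eta>0$. We prove the statement for time-$t$ tilts, for all $q,M,\delta$ simultaneously, by induction on $t\le1-\eta$ in steps of size at most $\eta e^{-3\Lambda-7}$. This suffices. Apply it to $P_{1-\eta}$, and complete the prefix according to the conditional law of $P$. This does not increase the relative entropy and changes $\Xi$ by at most $CC_\Xi\eta n$.

At $t=0$ the function $\phi$ oscillates by $o(n)$, so the untilted law works. Assume the statement at time $t$, and let $P$ be a tilt at the next time $t'$.

In the rest of this proof, $C$ may depend on $q$ and $M$. Choose $y$ small in terms of $q,M,\delta$. Take $R$ from Lemma 8 with $\Lambda=0$, and put $q'=q_R$. The remaining parameters are chosen in the order
$$K,\ \gamma_1,\ k,\ \gamma,\ \rho,\ M',\ \delta',\ \epsilon,$$
each in terms of the earlier ones and independently of $\mu$. An error is *negligible* if these choices make it smaller than $y$.

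**Step 1: many orthogonal solutions in the untilted graph.** Call a $q'$-refinement $\nu$ of a profile of $X^{(\rho)}$ *good* if
$$\mathbb E_\nu\Xi\le\mathbb E_\mu\Xi+C\sqrt y\,n,\qquad\log L_\nu\le\Xi-\mathbb E_\mu\Xi+Cyn\ \text{ everywhere}. \tag{4}$$

Let $X\sim Q_\mu$ and let $Y$ be a Gibbs sample. Apply Lemma 9 to the extra colours of $Y^{(R)}$ over $X^{(R)}$, and take $k$ independent copies $\lambda^1,\dots,\lambda^k$. Let $\boldsymbol\nu$ be their joint profile with $X^{(\rho)}$. Let $\nu^i$ be its marginals, and let $\hat\mu$ be the profile of $X^{(\rho)}$. W.h.p. $f(\hat\mu|\mu)=o(1)$.

Each $\lambda^i$ differs in $O(\gamma n)$ places from a sample whose profile satisfies (3) with $\epsilon=0$. Write $g_i$ for the value of $g$ on that sample. Adding the colours of $X^{(\rho)}$ can only decrease $f$, because it can be done in only one way. So
$$f(\nu^i|\hat\mu)\le\tfrac1n\mathbb E_\mu\Xi-g_i+2y.$$

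Since $\Xi(X')\ge\mathbb E_\mu\Xi-o(n)$ w.h.p., a typical value of $\lambda^i$ has conditional probability at most $\exp(ng_i-\mathbb E_\mu\Xi+yn)$ given $X$. Hence w.h.p. $\log N_{\nu^i}\ge\mathbb E_\mu\Xi-ng_i-2yn$, and the product of these bounds holds for $N_{\boldsymbol\nu}$. Thus we can fix $\boldsymbol\nu$ so that, with probability $n^{-O(1)}$,
$$\log L_{\nu^i}\ge-4yn\ \text{ for all }i,\qquad\log N_{\boldsymbol\nu}\ge n\sum_i\big(f(\nu^i|\hat\mu)-4y\big). \tag{5}$$
We can also require that its $k$ edge colours be pairwise within $\gamma$ of independence given the class of $\hat\mu$.

Every profile $\nu$ within $\gamma$ of some $\nu^i$ is good. For the first inequality in (4), the event in (5) has $Q_{\nu^i}$-probability at least $e^{-4yn-o(n)}$. Apply Fact 2(a) to $\Xi$ under both laws, and then Fact 2(b).

For the second, all but $O(\gamma n)$ stars of $\nu$ are stars of a genuine $Y^{(R)}$. Away from the exceptional stars, the colours of $Y$ determine the whole refinement. So $\log N_\nu\le\Xi-ng_i+yn$. Markov's inequality and the lower bound on $N_{\nu^i}$ give $f(\nu|\hat\mu)\ge\frac1n\mathbb E_\mu\Xi-g_i-Cy$, and (4) follows.

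**Step 2: replacing $\mu$ by $\hat\mu$.** Let $\mathcal E$ be the event that $X^{(\rho)}$ has profile $\hat\mu$ and that the prefix meets its classes in given typical numbers. It has untilted probability $n^{-O(1)}$.

Consider the joint profile of $X^{(\rho)}$ and the prefix. By genericity, its most likely value under $P$ has untilted probability at least $e^{-\epsilon n-o(n)}$. By Fact 2(a), that value is within $C_\rho\sqrt\epsilon$ of the typical one. Fact 2(b) couples the two conditional laws with prefixes that are $C_\rho\sqrt\epsilon\,n$ switches apart. Hence
$$P(\mathcal E)\ge e^{-C_\rho\Lambda\sqrt\epsilon\,n-o(n)}.$$
So $P(\cdot\mid\mathcal E)$ is a time-$t'$ tilt over $\hat\mu$, whose genericity error tends to zero with $\epsilon$. Passing to it changes relative entropies negligibly. From now on we call it $P$, and classes are those of $\hat\mu$. In classes of size $o(n)$, we take the time-$t$ and time-$t'$ prefixes to be equal.

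**Step 3: the induction hypothesis.** Put
$$\Xi'=\log\sum_{\lambda^1,\dots,\lambda^k}e^{-M'n\|\text{profile}-\boldsymbol\nu\|}.$$
By (5) and concentration, $\mathbb E_{\hat\mu}\Xi'\ge n\sum_i(f(\nu^i|\hat\mu)-4y)-o(n)$. Apply the induction hypothesis to $P_t$, $\Xi'$ and $\delta'$, and take a Gibbs sample for $\Xi'$.

Since $M'$ is large, its profile is within $\gamma$ of $\boldsymbol\nu$ with probability at least $1-\gamma$. Condition on this event. We obtain a law of $(X_t,X,\lambda^1,\dots,\lambda^k)$ whose $(X_t,X)$-marginal has relative entropy at most $3\delta'n$ from $P_t$. For $i$ uniform in $[k]$, subadditivity of entropy gives
$$\mathbb E_i\,H(\lambda^i\mid X_t,X)\ge n\,\mathbb E_if(\nu^i|\hat\mu)-Cyn. \tag{6}$$
We regard $\lambda^i$ as an assignment of colours to vertices and darts.

**Step 4: advancing the prefix.** Apply Lemma 10 to $S\mapsto\phi(X_t\cup S)$. Split the edges of $X$ outside $X_t$ into $S$ and $U$ according to $\Pi$, independently of the $\lambda^i$ given $(X_t,X)$. Put $X_{t'}=X_t\cup S$. Its law has relative entropy at most $3\delta'n$ from the prefix law of $P$.

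Let $H_i$ be the conditional entropy of the edge colour given the class, under $\nu^i$. We claim that
$$\mathbb E_i\,I(\lambda^i;U\mid X_t,S)\ge|U|\,\mathbb E_iH_i-yn. \tag{7}$$

Consider pairs consisting of an out-dart and an in-dart of the same class $c$. Define $\psi_i$ on such a pair to be $\min(K,1/\nu^i(a|c))$ if both darts have colour $a$ in $\lambda^i$, and $0$ otherwise. Weight the classes by their sizes. The class means of $\psi_i$ are, on average, at most $1+O(K\gamma)$. After subtracting these means, the functions $\psi_i$ have pairwise inner products $O(K^2\gamma)$. By Bessel's inequality, any bounded function has negligible correlation with them on average over $i$. The same argument on single edges shows that, on average over $i$, the colour frequencies of $\lambda^i$ on $U$ are negligibly far from those of $\nu^i$.

Reveal $U$ in uniformly random order. Let $r$ be the $\Pi$-conditional law of the next edge $e$. While at least $\gamma_1n$ edges remain, Lemma 10 bounds the density of $r$ in terms of $\gamma_1$, apart from classes of size $o(n)$. Therefore $\mathbb E\,r(\psi_i)\le1$ and $\mathbb E\log\psi_i(e)\ge H_i$, up to negligible errors and on average over $i$.

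By (V), the relative entropy from $r$ of the next edge, given $\lambda^i$ and the past, is at least $\mathbb E\log\psi_i(e)-\log\mathbb E\,r(\psi_i)$. Sum this over the steps. Without conditioning on $\lambda^i$, the relative entropy of $U$ from $\Pi$ is at most $3\delta'n$. The difference between the two is the mutual information, which proves (7).

Combining (6) and (7),
$$\mathbb E_iH(\lambda^i\mid X_{t'})\ge\mathbb E_i\big[nf(\nu^i|\hat\mu)+|U|H_i\big]-Cyn.$$
A uniform completion of $X_{t'}$ respects the dart colours $\lambda^i$ with probability at least $e^{-|U|\hat H_i}$. Here $\hat H_i$ is their empirical conditional entropy on $U$, which is negligibly far from $H_i$ on average. The Gibbs variational principle therefore gives
$$\mathbb E\log\sum_{\nu\text{ good}}\mathbb E_{\hat\mu}[L_\nu\mid X_{t'}]\ge-Cyn.$$
By (V), some good $\nu$ satisfies
$$\mathbb E_PL_\nu\ge e^{-Cyn}. \tag{8}$$

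**Step 5: recovering the uniform completion.** Let $P^*=L_\nu P/\mathbb E_PL_\nu$. This is the marginal of $Q_\nu$ tilted by $e^{\phi(X_{t'})}$. After averaging over the choice of prefix, the latter law is a $\Lambda$-Lipschitz tilt of $Q_\nu$. It is $Cy$-generic, because by (8) a test $T$ over $\nu$ has mean
$$\mathbb E_PT^\downarrow/\mathbb E_PL_\nu\le e^{Cyn}.$$

Apply Lemma 8 over $\nu$. With the first half of (4), it gives $\mathbb E_{P^*}\Xi\le\mathbb E_\mu\Xi+C\sqrt y\,n$. The second half of (4) then gives $\mathbb E_{P^*}\log L_\nu\le C\sqrt y\,n$. So
$$0\le D(P^*\|P)=\mathbb E_{P^*}\log L_\nu-\log\mathbb E_PL_\nu\le C\sqrt y\,n.$$
The left inequality and (8) show that $\mathbb E_{P^*}\log L_\nu\ge-Cyn$. By (4) again, $\mathbb E_{P^*}\Xi\ge\mathbb E_\mu\Xi-Cyn$. For small $y$ this is the statement at time $t'$. ∎

**Proposition 12 (Extension axiom).** *For every $\epsilon'>0$ there is $\epsilon>0$ with the following property. Let $\nu$ refine $\mu$ with $W(\nu,\mu)\le\epsilon$, and let $A$ be a large $\epsilon$-closed set over $\mu$. Then some large $\epsilon'$-closed set, over some profile $\nu'$, consists of refinements of members of $A$. Moreover $W(\nu,\nu')\le\epsilon'$, where we compare the colours of $\mu$ and the vertex colours of $\nu$.*

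*Proof.* Put $w=C\sqrt\epsilon$ with $C$ large. Form the test $\widetilde L_\nu$ as in Lemma 3(b). It combines likelihood ratios of profiles that are obtained from $\nu$ by marking at most $wn$ edges and moving their extra colours to the vertices. Let $\mathcal V$ be the set of profiles within $w$ of one of these. Each is within $W$-distance $Cw$ of $\nu$, and their number of colours depends only on $\nu$.

For a large constant $C'$, let $A_0$ be the set of $X\in A$ with $L_{\nu'}(X)<e^{-C'h(w)n}$ for all $\nu'\in\mathcal V$. We claim that $A_0$ is not large.

Suppose that $Q_\mu(A_0)\ge e^{-C_0n}$. Choose $M$ large in terms of $\nu$ and $w$, then $\Lambda$ large in terms of $M,\nu,w$ and $C_0$, and then $\epsilon_1$ small. Apply Lemma 3(d) to $\Phi=-\Lambda\,\mathrm{dist}(\cdot,A_0)$. This gives an $\epsilon_1$-generic tilt $P_1$ of some $Q_{\mu_1}$, with $\mathbb E_{P_1}\mathrm{dist}\le(C_0+o(1))n/\Lambda$.

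Lemma 7, applied to a typical set of $P_1$, gives $W(\mu_1,\mu)\le C\sqrt\epsilon$. So the underlying graphs of $Q_{\mu_1}$ and $Q_\nu$ can be coupled to differ in at most $wn$ edges with probability at least $1/2$.

Fix a set $S$ of darts. The $Q_\nu$-probability that $S$ is a union of edges and $(L_\nu)_S\le e^{-un}$ is at most $e^{-un}$. By a union bound, w.h.p. $(L_\nu)_S\ge e^{-Ch(w)n}$ for every set $S$ of at most $wn$ edges. Since $(L_\nu)_S$ does not depend on the matching inside $S$, we get $\widetilde L_\nu\ge e^{-Ch(w)n}$ with $Q_{\mu_1}$-probability at least $1/3$.

Choose a profile $\nu''$ occurring in $\widetilde L_\nu$ that achieves this bound with probability $n^{-O(1)}$. Put
$$\Xi=\log\sum_Ye^{-Mn\|\text{profile of }Y-\nu''\|},$$
where the profile ignores the extra colours of $\mu_1$. By concentration, $\mathbb E_{\mu_1}\Xi\ge n(f(\nu''|\mu)-Ch(w))$.

Apply Proposition 11 with $\delta=w$. The resulting law $P^*$ has $\mathbb E_{P^*}\mathrm{dist}\le(C_0+w+o(1))n/\Lambda$. As $\Lambda$ is large, some $X\in A_0$ has $\Xi(X)\ge n(f(\nu''|\mu)-Ch(w))$. As $M$ is large and $f$ is continuous, the dominant profile in $\Xi(X)$ lies in $\mathcal V$ and has likelihood ratio at least $e^{-Ch(w)n}$. This contradicts $X\in A_0$.

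So one $\nu'\in\mathcal V$ has $L_{\nu'}\ge e^{-C'h(w)n}$ on a large set $A_1\subseteq A$. Under $Q_{\nu'}(\cdot\mid A_1)$, a test $T$ has mean
$$\mathbb E_\mu[T^\downarrow;A_1]\big/\mathbb E_\mu[L_{\nu'};A_1]\le e^{(\epsilon+C'h(w))n+o(n)}.$$
A typical set of this law is the required one. ∎

### 4.5 "Model-Theoretic" Part

*Proof of Theorem 4.* We use induction on $F$. Part (ii) is equivalent to saying that no large $\epsilon$-closed set has $|F-F(\mu)|>\delta$ throughout.

**Ball densities.** Part (i) is local convergence of the configuration model. For (ii), Fact 2(c) lets us pass to a large subset with $o(n)$ short cycles and a constant profile $\mu_r$ of $X^{(r)}$. For large $r$, this profile determines $F$ up to $o(1)$. The test $L_{\mu_r}$ gives $-f(\mu_r|\mu)\le\epsilon$, and we conclude by (1).

**Connectives.** Both parts are preserved, using Fact 2(a) for (i).

**Quantifiers.** Let $F'(X)=\max_YF(Y)$. We first prove the following.

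(∗) *Given $\delta$, let $\epsilon$ be small. If $F'\ge a$ on a large $\epsilon$-closed set $A$, then some refinement $\nu$ has $F(\nu)\ge a-\delta$ and $W(\nu,\mu)\le C\sqrt\epsilon$.*

Take the optimal refinements of the members of $A$, and keep a large set with a common profile. Apply Lemma 3(d) to the logarithm of its indicator. We get a large $\epsilon$-closed set, over some $\nu$, on which $F\ge a$. The induction hypothesis gives $F(\nu)\ge a-\delta$. Lemma 7 gives the bound on $W$. This proves (∗).

Since $W$ controls all sizes, the conclusion of (∗) implies
$$\liminf_{N\to\infty}\mathbb E_\mu F'\ge a-\delta-C\,C_F\sqrt\epsilon. \tag{9}$$

For (i), take a subsequence attaining $\limsup\mathbb E_\mu F'$. Let $A$ be a typical set of $Q_\mu$, which is $0$-closed, and let $a$ be the limsup minus $\delta$. Then (9) shows that the liminf equals the limsup.

Inequality (9) also shows that, for small $\epsilon$, no large $\epsilon$-closed set has $F'>F'(\mu)+2\delta$.

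Finally, suppose that $F'<F'(\mu)-4\delta$ on a large $\epsilon$-closed set $A$. Applying (∗) to a typical set gives $\nu$ with $W(\nu,\mu)\le\epsilon$ and $F(\nu)\ge F'(\mu)-\delta$. Proposition 12 gives a large $\epsilon'$-closed set of refinements of members of $A$, with profile $\nu'$. If $\epsilon$ is small, then $F(\nu')\ge F(\nu)-\delta$. By the induction hypothesis, some member of this set has $F\ge F(\nu')-\delta\ge F'(\mu)-3\delta$. This contradicts the choice of $A$.

None of the thresholds used depends on $\mu$. ∎

### 4.6 Proof of the Main Result, Theorem 1

A term is Lipschitz in the features and feature variables, in the supremum norm. So, with an arbitrarily small uniform error, we may restrict all of them to finite grids.

Next remove all edges at vertices of degree greater than $\Delta$. By induction on terms, there are constants $r$ and $C_\tau$, independent of $\Delta$, such that the value of $\tau(\bar u)$ changes by at most
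$$C_\tau\big(\mathbf 1[\bar u\text{ is within distance }r\text{ of such a vertex}]+\text{the fraction of vertices with this property}\big).$$
The bound is uniform in the feature variables, so it passes through $\sup_Z$. In $G(n,c/n)$ the fraction is w.h.p. arbitrarily small for large $\Delta$. It therefore suffices to treat the truncated graph.

On graphs of degree at most $\Delta$, every term has the form
$$\tau(\bar u)=F_{\sigma(\bar u)}(X)+O(1/n).$$
Here $\sigma(\bar u)$ is the isomorphism type of a ball of bounded radius around $\bar u$, and each $F_\sigma$ lies in $\mathcal F$. This follows by induction on $\tau$:

- A local mean is a finite average of such functions.
- A global mean is a finite sum of such functions weighted by ball densities, since all but $O(1)$ vertices are far from $\bar u$.
- For $\sup_Z$, maximize separately over the values of $Z$ on the ball and over all $Z$. Changing $Z$ on the ball changes each $F_\sigma$ by $O(1/n)$.

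In particular, a closed term is within $O(1/n)$ of a member of $\mathcal F$.

Given its degrees, the truncated graph is a uniform simple graph. It is thus a configuration model conditioned on an event of probability bounded away from zero. Orient its edges at random, order the darts at random, and use the discretized features as vertex colours. The configuration model is then $Q_{\mu_n}$ for a random profile $\mu_n$ that converges in probability to a deterministic limit. Theorem 4(i) and Fact 2 give convergence in probability. Random regular graphs are treated in the same way, without truncation. ∎

## 5 Discussion

The proof applies to every bounded-degree configuration model with a convergent degree distribution. For one quantifier, take $F$ to be the distance from a given statistic to the set of coloured ball statistics that the graph can achieve. This gives local-global convergence of random regular graphs. Theorem 4 gives the same conclusion at every level of alternation.

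Our language omits the supremum over nodes of [ABL25]. Closed terms of our language can be used inside theirs, where they behave as constants and convergence in distribution is preserved. Allowing node suprema *inside* set quantifiers yields full monadic second-order logic, and we make no claim about that language.

The argument gives neither a closed formula for the limits nor a rate of convergence. We have not shown that the limits are computable. It would also be interesting to know whether Theorem 4(ii) holds for every isomorphism-invariant Lipschitz function, definable or not.

## Appendix A. Detection: Proof of Proposition 5

We first extract a stable belief-propagation fixed point from the planted model. We then use noisy copies of its messages as the colours of a test.

Fix $\eta$ small in terms of $y$. Constants $C_1$ may depend on $q$ and $\eta$, but not on $\mu$ or $\nu$.

### A.1 A stable fixed point

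**Softening the edges.** Let $\alpha(a|c)$ be the frequency under $\nu$ of the edge colour $a$ within the class $c$ of $\mu$. Put $\eta_a=1$ if $\alpha(a|c)<\eta/q$, and $\eta_a=\eta$ otherwise. For colours $a,b$ over $c$ define
$$\psi(a,b)=\frac{(1-\eta_a)\mathbf 1[a=b]}{\alpha(a|c)}+\frac{\eta_a\eta_b}{\sum_{a'}\eta_{a'}\alpha(a'|c)}.$$
Then $\psi$ is symmetric, $\sum_b\psi(a,b)\alpha(b|c)=1$, and $1/C_1\le\psi\le C_1$. It describes selecting each edge of colour $a$ with probability $\eta_a$ and rematching the selected darts within the classes of $\mu$. The selected fraction is at most $2\eta$.

**A Bayesian model.** Let $\beta$ be $1-\eta$ times the number of edges per vertex in $\nu$. Take $N$ independent stars $s_v\sim\nu$ and a Poisson number of edges with mean $\beta N$. Each edge picks a class $c$ according to its frequency, then colours $(a,b)$ with probability $\alpha(a|c)\alpha(b|c)\psi(a,b)$, and then uniformly random free darts of these colours. We discard the exponentially unlikely event that the darts run out.

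Pick $\theta$ uniformly in $[\theta_0,2\theta_0]$, where $\theta_0=\eta/\log(2q)$. *Pin* each vertex independently with probability $\theta$. The observer sees $\theta$, the edges, the $\mu$-stars, and the full stars of the pinned vertices. Let $b_v$ be the observed part of $s_v$.

Let $D_N$ be the relative entropy of the observation from the law in which edges ignore the hidden colours. Put $\kappa=\limsup D_N/N$. By Fact 2,
$$W(\nu,\mu)\le C\sqrt\kappa+C\eta. \tag{10}$$

The likelihood ratio of the observation is
$$\sum_s\prod_v\nu(s_v|b_v)\prod_{\text{edges}}\psi\cdot\Omega(s),\qquad\Omega=\prod_{\text{directions}}\ \prod_a\frac{\alpha(a|c)^{k_a}}{(n_a)_{k_a}}\prod_c(n_c)_{k_c}.$$
Here $n_a,n_c$ count darts, $k_a,k_c$ count used darts, and $(n)_k$ is the falling factorial. When these counts are typical, adding one vertex or edge multiplies $\Omega$ by $1+o(1)$. Atypical counts have exponentially small probability, and hence exponentially small expected posterior probability. The factor is always $N^{O(1)}$. So $\Omega$ can be ignored in such increments.

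**Pinning.** Let $T$ be a set of vertices chosen independently of the pins. The derivative of $H(s_T\mid\text{obs})$ in $\theta$ equals $-(1-\theta)^{-1}\sum_vI(s_T;s_v\mid\text{obs})$. Integrating over $\theta$ gives
$$\mathbb E\sum_vI(s_T;s_v\mid\text{obs})\le C_1|T|. \tag{11}$$
Thus boundedly many random free darts are asymptotically independent under the posterior. Moreover, a bounded reweighting at these darts changes all but $o(N)$ of the posterior marginals by $o(1)$.

**The tree.** Let $\pi_N$ be the empirical law, over the free darts, of the direction, the colour, and the posterior law of the colour. Pass to a subsequence along which $D_{N+1}-D_N\ge\kappa-o(1)$ and $(\theta,\pi_N)$ converges in law to some $(\theta,\pi)$.

Explore a ball of fixed radius behind a random free dart, and remove it. Up to $o(1)$ in total variation, the rest is the model on fewer vertices. The ball is a branching-process tree attached to it at uniformly random free darts of given colours. By (11), the rest has asymptotically the same $\pi_N$, and its posterior factorizes at the attachment darts.

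So in the limit, the posterior on the ball is the one obtained on the tree from independent boundary messages drawn from $\pi$. Write $\bar x$ for the partner of a dart $x$, and $m_x$ for the posterior law of the colour of $x$ given the half-tree behind it. Then
$$m_x(a)=\mathrm{BP}_x(m)(a)\ \propto\sum_{s:\,s_x=a}\nu(s|b_v)\prod_{x'\ne x}(\psi m_{\bar x'})(s_{x'}),$$
where $x'$ ranges over the used darts at the vertex $v$ of $x$.

The root is itself a random free dart, so given $(\theta,\pi)$ its message again has law $\pi$. Hence the messages extend consistently to the infinite tree. If $o$ is the root of a half-tree, (11) gives $\mathbb E\chi\le C_1$, where
$$\chi=\sum_vI(s_o;s_v\mid\text{obs})$$
is computed on that half-tree given $(\theta,\pi)$.

**The Bethe formula.** Define
$$Z_v=\sum_s\nu(s|b_v)\prod_{x\text{ used}}(\psi m_{\bar x})(s_x),\qquad Z_e=\sum_{a,b}m_x(a)\psi(a,b)m_{\bar x}(b),$$
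and put $\mathcal B=\mathbb E\log Z_v-\beta\,\mathbb E\log Z_e$, computed on the tree given $(\theta,\pi)$.

Remove vertex $N+1$ from the model of size $N+1$. Reattach each of its edges to a uniformly random free dart of the appropriate colour. The result is exactly the model on $N$ vertices with a Poisson$(\beta(N+1))$ number of edges.

Relative to the common part, the vertex contributes $\mathbb E\log Z_v$ to the expected log-likelihood ratio, and the reattached edges contribute $2\beta\,\mathbb E\log Z_e$. The surplus edges contribute $\beta\,\mathbb E\log Z_e$ relative to $D_N$. Therefore $D_{N+1}-D_N\to\mathbb E\mathcal B$, and so $\mathbb E\mathcal B\ge\kappa$.

Since $|\mathcal B|\le C_1$, Markov's inequality lets us fix $(\theta,\pi)$ with
$$\mathcal B\ge\kappa-\eta,\qquad\chi\le C_1. \tag{12}$$

**Stability and locality.** The derivative of the root message with respect to a message entering $v$ is a posterior covariance between bounded functions of $s_o$ and $s_v$. The effect of replacing that message arbitrarily is also bounded by such a covariance. Let $a_k$ be the expected sum of squared derivatives over the messages at depth $k$. Pinsker's inequality and (12) give
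$$\sum_ka_k\le C_1.$$

Let $m^0_x$ be the conditional expectation of $m_x$ given the half-tree to depth $\rho_1$, *including its hidden stars* and pins. Given the hidden colours, the messages entering at any one depth are independent. Some depth below $\rho_1$ contributes at most $C_1/\rho_1$ to $\chi$. The Efron–Stein inequality at that depth gives
$$\mathbb E|m_x-m_x^0|^2\le C_1/\rho_1. \tag{13}$$

### A.2 The test

Return to the given graphs $X$ and $Y$. Delete each edge with probability $\eta$, rematch as described by $\psi$, and pin vertices with probability $\theta$. Call the resulting observed graph $X'$.

By Lemma 3(a) and (b), a test that is large on $X'$ w.h.p. gives a test on $X$, at a loss of $Ch(\eta)n$ in the logarithm. The local statistics of $X'$, together with the hidden stars, are arbitrarily close to those of the tree if $\rho$ is large and $\delta$ is small. In particular, we can evaluate $m^0$ on $X'$.

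We choose parameters in the order $\epsilon_0,\epsilon,R,\sigma,\rho_1$, and finally $\rho$ and $\delta$. All choices are independent of $\mu$ and $\nu$.

Extend $\mathrm{BP}$ from a neighbourhood of the probability vectors to a map with bounded first and second derivatives. Let $J$ be its Jacobian at $m^0$ on $X'$. This is a $d\times d$ matrix, with $d\le q\Delta n$ and operator norm at most $C_1$.

Write $|J|_2^2=\frac1n\operatorname{tr}J^{\mathsf T}J$. For bounded $k$ we have $|J^k|_2^2\le\Delta a_k$, up to an arbitrarily small error. Since there are few short cycles, $\operatorname{tr}J^k=o(n)$ for $k\ge1$, and different powers of $J$ have asymptotically disjoint supports.

Choose $R\le C_1/\epsilon^2$ with $a_R\le\epsilon^2$. Put $A=\sum_{k<R}J^k$, so that $|A|_2\le C_1$.

**Claim.** *If $\epsilon$ is small enough, then $\log\det(AA^{\mathsf T}+\epsilon^2I)\ge-\epsilon_0n$.*

*Proof.* Use the polar decomposition to find an orthogonal $O$ such that $G=I-J+\epsilon O$ has all singular values at least $\epsilon$. Put $J'=J-\epsilon O$.

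Fix a small $t>0$. For $|z|\le1+t$ we have $|1-z|\le|1+2t-z|$. So a Taylor polynomial $p$ of $\log(1-z/(1+2t))$, with $p(0)=0$, satisfies
$$\log|1-z|\le\operatorname{Re}p(z)+3t\qquad(|z|\le1+t).$$
By Schur's inequality, at most $n|J'^k|_2^2(1+t)^{-2k}$ eigenvalues of $J'$ lie outside this disc. All eigenvalues are bounded. Fix $k$ large, and then take $\epsilon$ small, so that $|J'^k|_2\le C_1$ and $\operatorname{tr}p(J')/n$ is small. Summing over the eigenvalues gives $\log|\det G|\le\epsilon_0n/4$.

Next, $GA=I-J^R+\epsilon OA$, so $|GA-I|_2\le C_1\epsilon$. Hence the singular values of $GA$ are within $C_1\epsilon$ of $1$ in mean square, and at most $C_1\epsilon^2n$ of them are below $1/2$. Since $GG^{\mathsf T}\succeq\epsilon^2I$,
$$\log\det(AA^{\mathsf T}+\epsilon^2I)\ge\log\det\big(GA(GA)^{\mathsf T}+\epsilon^4I\big)-2\log|\det G|\ge-C_1\epsilon n-\epsilon_0n/2.\qquad∎$$

Let $\xi,\xi'$ be independent standard Gaussian vectors, and put
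$$\ell=m^0+\sigma(A\xi+\epsilon\xi').$$
Round each coordinate to a grid of mesh $\sigma^2$, and merge all values outside $[-2,2]$ into one. The merging has a vanishing effect on the entropies below as $\sigma\to0$. Colour each edge by the pair $(\ell_x,\ell_{\bar x})$.

By the Claim, this random refinement of $X'$ has entropy at least
$$\tfrac d2\log(2\pi e/\sigma^2)-\epsilon_0n. \tag{14}$$
Its profile concentrates, because the dependence has finite range. We bound the value of $f$ at this profile in three parts.

*Outgoing messages.* Take $\sigma$ small, and then take $\rho_1$ so large that the error in (13) is $o(\sigma^2)$. Taylor's formula gives
$$\ell-\mathrm{BP}(\ell)=\sigma\big((I-J^R)\xi+\epsilon(I-J)\xi'\big)+\text{error},$$
where the error has mean square $o(\sigma^2)$ per coordinate. The expected squared norm is at most $\sigma^2(d+C_1\epsilon n)$. A Gaussian code therefore describes the outgoing messages at all vertices, given the incoming ones and the observed stars, at total cost at most $\frac d2\log(2\pi e/\sigma^2)+\epsilon_0n$.

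*Incoming messages.* Let $\mathcal H$ be the sum, over all used darts, of the entropy of the rounded message on a random dart of that class and direction. On the tree, the messages entering a vertex have joint density $Z_v$ with respect to the product of their class marginals. Apply (V) to $\log Z_v$, which is bounded and Lipschitz. The total entropy of the incoming messages, given the observed stars, is at most
$$\mathcal H-n\,\mathbb E\log Z_v+\epsilon_0n.$$

*Edges.* On the tree, the observed data on the two sides of an edge have joint density $Z_e$ with respect to the product of their marginals. If $m^0$ is replaced by $m$, then $\ell_x$ and $\ell_{\bar x}$ are functions of these data and of disjoint sets of noise variables. Their mutual information given the class is then at most $\mathbb E\log Z_e$.

Because of the noise $\sigma\epsilon\xi'$, replacing $m$ by $m^0$ changes their joint law arbitrarily little in total variation. The number of rounded values is fixed. So the total entropy of the edge colours, given their classes, is at least
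$$\mathcal H-n\beta\,\mathbb E\log Z_e-\epsilon_0n.$$

The terms $\mathcal H$ cancel, and we obtain
$$nf\le\tfrac d2\log(2\pi e/\sigma^2)-n\mathcal B+3\epsilon_0n.$$
Comparing with (14), some likelihood ratio on $X'$ has logarithm at least $(\mathcal B-4\epsilon_0)n-o(n)$. The proposition now follows from (10) and (12). ∎

## Appendix B. Rewiring: Proof of Proposition 6

We modify a sample so that it has planted local statistics, while keeping its law close to $\hat P$ in relative entropy.

**Choice of radius.** For each $R$, take $\rho$ and $\delta$ from Proposition 5 for $q_R$ and $y$. The procedure below uses a bounded number of rounds, depending on $\rho$ and $\delta$. It inspects $Y$ only within some radius $R'=R'(R)$.

The sequence $f(\nu_r|\nu)$ is nonincreasing. It is at least $-C\Lambda$, since $\hat P\le e^{C\Lambda n}Q_\nu$. Fix $\gamma$ small in terms of $\Lambda$ and $y$. By iterating $R\mapsto R'$, we find $R_0$, depending only on $\Lambda,q,y$, and $R<R'\le R_0$ with
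$$f(\nu_R|\nu)-f(\nu_{R'}|\nu)\le\gamma. \tag{15}$$

**The procedure.** Draw $Y\sim\hat P(\cdot\mid\mathcal G)$, and work with the classes of $Y^{(R)}$. Give the edges independent geometric labels with parameter $p$. Starting from the stars alone, build a new graph in rounds $j=1,\dots,\lceil p^{-1}\log(1/\eta)\rceil$. Edges with later labels share one final label and are added unchanged at the end.

In round $j$, the *type* of a dart is its ball of radius $2\rho$ in the graph built so far. For each class $c$, tabulate the pairs of types on its $m_{c,j}$ edges with label $j$. Let $I_{c,j}$ be the mutual information of this table.

Change the table to the product table with the same margins, up to rounding. To do so, choose the surplus edges of each cell uniformly, and rematch their darts uniformly subject to filling the deficient cells. Then add the edges of label $j$.

Call the result $Y^*$. Since the stars of $Y^{(R)}$ are preserved, $(Y^*)^{(R)}$ has profile $\nu_R$.

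**Few edges change.** Every round consists of local choices and uniform bijections between locally defined sets of darts. By induction on the round, the local statistics of the union of old and new edges concentrate. The limiting tables depend only on $\nu_{R'}$, provided that the input has $o(n)$ short cycles. By Fact 2(c), the tables are therefore the same for our input and for an input drawn from $Q_{\nu_{R'}}$.

Suppose instead that the input is drawn from $Q_{\nu_R}$. Given the dart labels and the earlier rounds, each class of round $j$ is a uniform bijection. Hence $\mathbb E\exp(\sum m_{c,j}I_{c,j})\le n^{O(1)}$. By (15), $Q_{\nu_{R'}}$ is this law conditioned on an event of probability at least $e^{-\gamma n-o(n)}$. So w.h.p.
$$\sum m_{c,j}I_{c,j}\le\gamma n+o(n).$$
By Pinsker's inequality, at most $wn$ edges change, where $w=C\sqrt\gamma$.

**The local statistics are planted.** Let $\zeta_j$ be the distribution of $\rho$-balls before round $j$. Each free dart is used in that round with probability $p$. By construction, the types at the two ends of a new edge are empirically independent given its class. A ball gains two or more edges with frequency $O_\rho(p^2)$. So
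$$\zeta_{j+1}=\zeta_j+p\,\mathcal L_j(\zeta_j)+O_\rho(p^2),$$
where $\mathcal L_j$ describes attaching an independent ball at a free dart.

The map $\mathcal L_j$ is $C_\rho$-Lipschitz in total variation, whatever the number of colours. The model $Q_{\nu_R}$ obeys the same recursion. So the final distributions differ by at most $C_\rho(\eta+p\,\eta^{-C_\rho})$. This is less than $\delta$ for suitable $\eta$ and $p$.

**Little entropy is lost.** Let $S$ be the set of rematched darts. Let $s_{c,j}=w_{c,j}m_{c,j}$ be the number of rematched edges in class $c$ and round $j$. Given $Y^*$ and the dart labels, the pair $(Y,S)$ has entropy at most
$$Ch(w)n+\mathbb E\sum\log s_{c,j}!+o(n).$$

Conversely, the normalized table of deficits is bounded by $1/w_{c,j}$ times the product table. Its mutual information is therefore at most $\log(1/w_{c,j})$. So, given $Y$ and the labels, the pair $(Y^*,S)$ has entropy at least
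$$\mathbb E\sum\big(\log s_{c,j}!-s_{c,j}\log(1/w_{c,j})\big)-o(n)\ \ge\ \mathbb E\sum\log s_{c,j}!-Ch(w)n-o(n).$$

The labels have maximal entropy given $Y$, subject to their asymptotic frequencies, and these frequencies are the same for $Y^*$. It follows that $H(Y^*)\ge H(Y)-Ch(w)n-o(n)$. The tilt is $\Lambda$-Lipschitz, and the law of $Y$ has relative entropy $o(n)$ from $\hat P$. Hence
$$D(Y^*\|\hat P)\le C(\Lambda w+h(w))n+o(n)\le yn/2.$$

In particular, by Fact 2(c), $Y^*$ has $o(n)$ short cycles w.h.p. So Proposition 5 applies to $(Y^*)^{(R)}$ over its underlying graph of profile $\mu_R$. Average over all likelihood ratios with the permitted number of colours, and use Lemma 3(a) to obtain a single test over $\mu$.

After decreasing $y$ at the outset, the event in Proposition 6 holds for $Y^*$ w.h.p. The bound on relative entropy then shows that its $\hat P$-probability is at least $e^{-yn}$. ∎

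## Appendix C. Orthogonal Copies: Proof of Lemma 9

Let $\lambda$ denote the sampled extra colours, and let $x,x'$ be independent uniformly random out-darts. For a partial graph $X_s$ with $s$ edges, define the vector
$$G(X_s,x,x')=\Big(\Pr[\lambda(x)=\lambda(x')=a\mid X_s]\Big)_{a\in[q]}.$$
When the edges are revealed in random order, this is a martingale whose squared increments have total expectation at most $1$.

Fix $\eta\ll\gamma$. We can choose $s\in[(1-2\eta)m,(1-\eta)m]$ so that the expected squared increment at $s$ is at most $C/(\eta m)$, and the preceding $\log m$ increments have total $o(1)$. By exchangeability of the edges,
$$\mathbb E\sum_{e\in X_s}|G(X_s)-G(X_s-e)|^2\le C/\eta.$$
So for some $r\le\rho/2$, the edges leaving the $r$-balls around $x$ and $x'$ contribute at most $C/(\eta\rho)$ to this sum.

Condition on the two balls, on which of their darts lead outside, and on all edges that do not meet them. Up to $o(1)$ in total variation, the outer ends of the leaving edges are independent uniform free darts in their classes. By the Efron–Stein inequality, $G$ is within $C/(\eta\rho)$ in mean square of its average over these outer ends.

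Now take a second random pair of darts whose balls have the same isomorphism types. Removing the boundedly many edges that meet this second pair of balls changes $G$ at the first pair by $o(1)$, by the choice of $s$. The same holds with the pairs exchanged. Once all four balls are detached, a vertex permutation exchanges the two pairs and fixes everything else. The two averages are then equal by invariance. It follows that
$$\mathbb E\,\big|G(X_s,x,x')-\Gamma_{X_s}(\sigma(x),\sigma(x'))\big|^2\le C/(\eta\rho)+o(1)$$
for some bounded function $\Gamma_{X_s}$, where $\sigma$ denotes the type of the $r$-ball in $X_s$.

Let $u$ be the indicator of a colour in the other copy, centred within each class of $X^{(\rho)}$. Given $X$, it is independent of the kept edges and of $\lambda$. Apart from $o(n)$ darts near short cycles, the conditional law of $\sigma(x)$ given $X$ depends only on the class of $x$ in $X^{(\rho)}$. The law of large numbers therefore gives $\sum_{x:\,\sigma(x)=\sigma}u(x)=o(n)$ for every type $\sigma$. Hence
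$$\mathbb E\Big(\frac1m\sum_x\mathbf 1[\lambda(x)=a]\,u(x)\Big)^2=\mathbb E\big[G_a(X_s,x,x')\,u(x)u(x')\big]\le C(\eta\rho)^{-1/2}+o(1).$$

Copying the colours to $X$ changes at most a $2\eta$ fraction of them. Take $\rho$ large, sum over the $q^2$ pairs of colours, and apply Markov's inequality. ∎
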